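# Neuhauser's conjecture is false: reversal and coexistence in the multitype contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neuhauser conjectured in 1992 that when two contact processes with the same dispersal kernel compete on $\mathbb Z^d$, the type with the larger birth-to-death ratio excludes the other. We disprove this in two ways. First, in the nearest-neighbour model in every dimension $d\ge2$, and for every range at least 2 in dimension one, the type with the smaller ratio can drive out the other at linear speed. Second, competitive exclusion itself fails. In every dimension and for every pair of distinct death rates, there is a common symmetric finite-range kernel for which the two types coexist on an open set of parameters.

## 1. Introduction

Let $p$ be a symmetric, finitely supported probability on $\mathbb Z^d\setminus\{0\}$. The multitype contact process $\xi_t\in\{0,1,2\}^{\mathbb Z^d}$ has the following transitions at a site $x$, for $i=1,2$:
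$$
i\to0\ \text{ at rate }\delta_i,\qquad 0\to i\ \text{ at rate }\beta_i\sum_y p(x-y)\mathbf 1\{\xi(y)=i\}.
$$
Write $\rho_i=\beta_i/\delta_i$. We list the parameters in the order $(\beta_1,\delta_1,\beta_2,\delta_2)$. Throughout, $|x|$ is the $\ell^\infty$ norm and $B_s=\{x\in\mathbb Z^d:|x|\le s\}$.

### Known results

The case $\delta_1=\delta_2$ is well understood. Neuhauser [N] proved that the type with the larger birth rate excludes the other. Mountford, Barrios Pantoja and Valesin [MPV] proved that it does so at linear speed, and established complete convergence. On $\mathbb Z$ with equal birth rates, the interface between the types is tight (Valesin [V]) and converges to Brownian motion (Mountford and Valesin [MV]). Alvarenga and Valesin [AV] proved tightness and a central limit theorem for the nearest-neighbour interface with unequal birth rates.

For unequal death rates, the central question is the following conjecture of [N]. It is Problem 1 in Durrett's survey [D3].

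> **Conjecture.** If $\rho_2>\rho_1$, and the initial law is translation invariant and almost surely contains 2's, then $P(\xi_t(0)=1)\to0$.

This is what the mean-field equations predict. By monotonicity it holds when type 2 has both the larger birth rate and the smaller death rate. Stover [S] gave a further sufficient condition for survival of type 2, far from the conjectured threshold. Simulations by de Oliveira and Dickman [OD] at $\rho_1=\rho_2$ found an advantage for the longer-lived type in small systems, which disappeared in large ones.

A weaker belief, recorded in [La], is that on the lattice the two types coexist only on a Lebesgue-null set of parameters. Coexistence for intervals of birth rates was known on trees [CS], on two-scale graphs [La], and with different kernels together with forest fires [CD].

### New results

**Theorem 1 (reversal).** *Let $N\subset\mathbb Z^d\setminus\{0\}$ be finite and symmetric, contain the unit vectors, and have $k=\#N>2$ elements. Let $p$ be uniform on $N$. For every sufficiently large $M$ there are $c>0$ and a neighbourhood of $(kM,1,kM^2,M)$ in which the following hold, for every initial configuration containing a 1.*

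1. $\liminf_{t\to\infty}P(\xi_t(0)=1)>0$.
2. *Almost surely on the event that the 1's never die out, $B_{ct}$ contains no 2 at time $t$, for all large $t$.*

At the centre of this neighbourhood $\rho_1=\rho_2$, so the neighbourhood contains an open set on which $\rho_1<\rho_2$. On that set, $P(\xi_t(0)=2)\to0$ from every configuration with infinitely many 1's. The conjectured winner is excluded.

Let $p_{\eta,L}$ be the mixture of the uniform law on the $2d$ unit vectors, with weight $\eta$, and the uniform law on $B_L\setminus\{0\}$, with weight $1-\eta$. Say that type $i$ *persists* if $\inf_tP(\xi_t(0)=i)>0$ when the initial states are independent and uniform on $\{1,2\}$.

**Theorem 2 (coexistence).** *Let $d\ge1$, $0<\delta_1<\delta_2$ and $\rho>1$. For all sufficiently small $\eta>0$ and all $L\ge L_0(\eta)$, the process with kernel $p_{\eta,L}$ has the following properties throughout a neighbourhood of $(\rho\delta_1,\delta_1,\rho\delta_2,\delta_2)$.*

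1. *Type 1 persists.*
2. *If $\rho>2\delta_2/(\delta_2-\delta_1)$, then both types persist, and there is a translation-invariant stationary distribution under which both types almost surely occupy infinitely many sites.*

Thus the hypothesis $\delta_1=\delta_2$ in Neuhauser's theorem is sharp. For any other ratio of death rates, competitive exclusion fails for some kernel, even on $\mathbb Z$ and $\mathbb Z^2$.

We do not settle the conjecture for the nearest-neighbour kernel on $\mathbb Z$. Nor do we decide whether an open coexistence region exists for uniform kernels.

### Methods

For Theorem 1 we let $M\to\infty$. In the limit, the number of adjacent pairs of 2's has zero drift, except for one strictly negative term coming from the loss of isolated pairs.

For Theorem 2 we show that each type can invade the other. An exact identity reduces the relevant quantity, which first appears at order $\eta^4$, to a computation on three sites.

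We borrow several general ideas: block constructions [BD], exclusion through non-percolation of bad blocks [D1], exponentially weighted Lyapunov functions [GS], mutual invasibility [D2], and kernels mixing local and global dispersal [BS].

## 2. Monotonicity and blocks

We use the usual Poisson graphical construction, with death marks and birth arrows for each type. We arrange that death marks at rate $\delta_*=\min(\delta_1,\delta_2)$ are *common* to both types. Order the states by $2<0<1$. Every mark acts monotonically on configurations.

For $A\subset\Lambda$ with $\Lambda$ finite, let $\xi^{A,\Lambda}$ be the process that starts with 1's on $A$ and 2's elsewhere, with all sites outside $\Lambda$ frozen in state 2. If $\xi_0\equiv1$ on $A$, then $\xi_t\ge\xi^{A,\Lambda}_t$ for all $t$. Since $\xi^{A,\Lambda}$ is a finite Markov chain, its probabilities over a bounded time interval are continuous in the parameters.

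Call the points of $\mathbb Z^d\times\mathbb Z_{\ge0}$ *cells*. Two cells are adjacent if their $\ell^\infty$ distance is 1. The *cone* is $\{(z,n):|z|\le n\}$. Suppose each cell is randomly open or closed. A cell $(z,n)$ is *reached* if there are open cells $(z_j,j)$, $0\le j\le n$, with $z_0=0$, $z_n=z$ and $|z_{j+1}-z_j|\le2$.

**Lemma 3.** *There is $\varepsilon_0=\varepsilon_0(d)>0$ with the following property. Suppose that $P(\text{all cells of }C\text{ are closed})\le\varepsilon_0^{\#C}$ for every finite set $C$. Then:*

*(a) Each cell of the cone is reached with probability at least $0.9$.*

*(b) With probability at least $0.9$, for all large $n$, no path of adjacent unreached cells in the cone joins a cell at level $n$ to a cell at distance at least $n/5$ from it.*

*Proof.* Call a finite connected set of cells *$\alpha$-heavy* if at least a fraction $\alpha$ of its cells are closed. At most $C_d^{\,s}$ connected sets of size $s$ contain a given cell, and each is $\alpha$-heavy with probability at most $2^s\varepsilon_0^{\alpha s}$. So for any $\alpha>0$, if $\varepsilon_0$ is small enough,
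$$
P(\text{a given cell lies in an $\alpha$-heavy set of size}\ge s)\le20^{-s},\qquad s\ge1.\tag{1}
$$

*Step 1. There is $\alpha=\alpha(d)>0$ such that, if a cell $u=(z,n)$ of the cone is not reached, then $u$ or the origin lies in an $\alpha$-heavy set.*

We may assume that $u$ is open. Choose $\pi(0)=0,\dots,\pi(n)=z$ with steps of norm at most 1. Embed the rectangle $[0,\lfloor n/2\rfloor]\times[0,\lceil n/2\rceil]\subset\mathbb Z^2$ by
$$
(i,j)\mapsto\big(\pi(i+j)+(i-\lfloor (i+j)/2\rfloor)e_1,\ i+j\big).
$$
The two extreme corners map to the origin and to $u$, and no open up-right path joins them.

Let $W$ be the set of points accessible from $(0,0)$ by up-right paths that are open except possibly at their last point. The edge boundary of $W$ contains a self-avoiding dual path from the left or top side to the bottom or right side, with $W$ on its right. Let $s$ be its length.

The coordinate $i-j$ is negative at the start of this path and nonnegative at its end. Hence the path starts within distance $s$ of one of the two corners, and at least half of its steps go east or south. Each such step has a closed point of $W$ on its right, and each point accounts for at most two such steps. So a connected set of $O(s)$ points contains one of the corners and at least $s/4$ closed points. Its image lies in a connected set of $O(s)$ cells. This proves Step 1.

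*Step 2. If every cell $u$ of a finite path lies in an $\alpha$-heavy set $A_u$, then some $(\alpha/5)$-heavy set contains both ends of the path.*

Choose a maximal disjoint subfamily $A_{u_1},A_{u_2},\dots$ greedily, in order of decreasing size. Each cell of the path is within distance $2\#A_{u_i}-2$ of some $u_i$. Assign it such an index, and erase loops from the resulting sequence of indices.

Join the start of the path, the successive remaining $u_i$, and the end of the path by shortest paths. These add at most $4\sum\#A_{u_i}$ cells to the union of the remaining sets $A_{u_i}$. This proves Step 2.

Now choose $\varepsilon_0$ so that (1) holds for $\alpha/5$. Step 1 gives (a). With probability at least $0.95$, the origin lies in no $\alpha$-heavy set. On that event, a path as in (b) puts a level-$n$ cell of the cone in an $(\alpha/5)$-heavy set of size at least $n/5$. Since $\sum_n(2n+1)^d20^{-n/5}<\infty$, (b) follows from Borel–Cantelli. ∎

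We apply the lemma as follows. Suppose that, given the history up to time $nT$, the cell $(z,n)$ depends only on the marks in $(Lz+B_{KL})\times[nT,(n+1)T]$, and is closed with conditional probability at most
$$
\varepsilon_K:=\varepsilon_0^{(2K+1)^d}.
$$
Then the hypothesis of Lemma 3 holds: restrict $C$ to its most frequent residue class of $z$ modulo $2K+1$, and condition level by level.

## 3. Proof of Theorem 1

In this section $x\sim y$ means $x-y\in N$, and graph notions on $\mathbb Z^d$ refer to this graph. At the parameters $(kM,1,kM^2,M)$, the 1's die at rate 1 and give birth at rate $M$ along each edge. The 2's die at rate $M$ and give birth at rate $M^2$ along each edge.

### 3.1 The limit process

Call a configuration *stable* if it has no vacant site and every 2 has a neighbouring 2. Identify it with its set $F$ of 2's. Let $n_F(x)$ be the number of neighbours of $x$ in $F$. A *dimer* is a component of $F$ with exactly two sites.

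Define a process $F_t$ on stable configurations by the following rules.

- **(i)** A site $x\notin F$ with $n_F(x)\ge1$ is added at rate 1.
- **(ii)** A site $x\in F$ is removed at rate $(k-n_F(x))/n_F(x)$, together with any sites that thereby become isolated.
- **(iii)** In addition, each dimer is removed at rate 2.

These rates are bounded and have finite range. For a box $\Lambda$, let $F^\Lambda_t$ be the version in which all sites outside $\Lambda$ stay in $F$.

**Lemma 4.** *Fix a box $\Lambda$, a time $T\ge1$, and $A\subset\Lambda$ such that $A^c$ is stable. One can couple $\xi^{A,\Lambda}$ with $F^\Lambda$, started from $A^c$, so that the following hold with probability tending to 1 as $M\to\infty$.*

- *Every site that is in state 2 at some time in $[0,T]$ belongs to $\bigcup_{s\le T}F^\Lambda_s$.*
- *$\xi^{A,\Lambda}_T$ is the stable configuration $F^\Lambda_s$ for some $s\in[T-1,T]$.*

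*Proof.* Constants may depend on $\Lambda$ and $T$. Define the *outcome* of a configuration in two steps. First, fill with 2's every vacant component that is adjacent to a 2. Then replace all remaining vacancies and all isolated 2's by 1's.

We claim that the chain hits the stable set in mean time $O(1/M)$, and that with probability $1-O(1/M)$ it does so at the outcome.

While some vacancy is adjacent to a 2, births of 2's have total rate at least $M^2$, and all other transitions have total rate $O(M)$. So the first step is completed without interference with probability $1-O(1/M)$.

After that, call the birth of a 1 or the death of an isolated 2 *progress*. Progress leaves no vacancy adjacent to a 2. It has rate at least $M$ until the outcome is reached, which takes at most $2\#\Lambda$ such transitions. There are two other kinds of transition. Deaths of 1's have rate $O(1)$. Deaths of non-isolated 2's have rate $O(M)$, and each is undone by the next transition with probability $1-O(1/M)$. This gives the claimed probability. It also shows that, from any state, the stable set is hit within time $1/M$ with probability bounded below. The bound on the mean follows.

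Now consider excursions from a stable configuration $F$. A 1 at $x$ dies at rate 1. The outcome is $F\cup\{x\}$ if $n_F(x)\ge1$, and $F$ otherwise. This gives (i).

A 2 at $x\in\Lambda$ dies at rate $M$. Put $n=n_F(x)$. The next transition occurs after mean time $O(M^{-2})$, and it restores $F$ except in the following cases.

- With probability asymptotic to $(k-n)/(nM)$, a 1 is born at $x$. The outcome is as in (ii).
- With probability asymptotic to $1/(nM)$ for each other site $z\in F\cap\Lambda$, the 2 at $z$ dies. The outcome is $F$ unless $\{x,z\}$ is a dimer, in which case it is $F\setminus\{x,z\}$. The two possible orders give the rate 2 in (iii).
- With probability $O(M^{-2})$, a 1 dies.

So the chain watched only while it is stable has rates converging to those of $F^\Lambda$. Excursions in which a 2 appears outside the union of the initial and final sets occur at rate $O(1/M)$.

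Finally, the sum over transitions out of $F$ of the rate times the mean return time to the stable set is $O(1/M)$. Decomposing over the start of the current excursion, the chain is unstable at any given time with probability $O(1/M)$. Hence, with probability tending to 1, it is stable at time $T$ and has spent less than one unit of time unstable. ∎

### 3.2 The 2's retreat in the limit process

**Lemma 5.** *There is $c_0>0$ such that, if $F_0=\mathbb Z^d\setminus B_{4dL}$, then for every fixed $C_0$,*
$$
P\big(F_t\cap B_{2L+c_0t}=\emptyset\text{ for all }t\le C_0L\big)\to1\qquad(L\to\infty).
$$

*Proof.* For $\theta\in(0,1]$ put $\psi(x)=e^{-\theta\|x\|_1}$, and give the edge $\{x,y\}$ the weight $\psi(x)+\psi(y)$. Define three total weights:

- $\Phi(F)$, of the edges with both ends in $F$;
- $\Gamma(F)$, of the *boundary edges*, those with exactly one end in $F$;
- $\Delta(F)$, of the dimers.

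Until $\theta$ is fixed, constants do not depend on it. Let $\mathcal G$ be the generator of $F_t$.

Rule (i) increases $\Phi$ at rate exactly $\Gamma$. Rule (ii) at $x$ destroys $n_F(x)$ internal edges at rate $(k-n_F(x))/n_F(x)$, and $k-n_F(x)$ is the number of boundary edges at $x$. The weights of edges at $x$ agree up to a factor $1+O(\theta)$. Therefore
$$
\mathcal G\Phi\le C\theta\,\Gamma-2\Delta.\tag{2}
$$
Every transition occurs at an end of a boundary edge and changes boundedly many nearby edges. Thus $\mathcal G\Gamma\le C\Gamma$, and for every stable $F$,
$$
E_F\int_0^1\Gamma(F_t)\,dt\le C\,\Gamma(F).\tag{3}
$$

Next we show that, for some $c_1>0$,
$$
E_F\int_0^1\Delta(F_t)\,dt\ge c_1\Gamma(F).\tag{4}
$$
There is $a\in N$ such that deleting $0$ and $a$ leaves the graph connected. If $d\ge2$, take $a=e_1$. If $d=1$, take any $a\ge2$ in $N$; the three remaining intervals are joined by the edges $\{-1,a-1\}$ and $\{1,a+1\}$. This is where we use $k>2$.

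Consider a boundary edge with ends $x\notin F$ and $y\in F$. Choose $z\in\{y+a,y-a\}$ with $z\ne x$, and add $z$ by rule (i) if it is not in $F$. Join $x$ to every neighbour of the set $\{y,z\}$ by a path of bounded length that avoids $y$ and $z$. Remove the sites of $F$ on these paths in order. Each removal has rate at least $1/k$, because the preceding site is outside $F$. At the end, $\{y,z\}$ is a dimer.

With probability bounded below, these transitions occur by time $1/2$ and nothing else changes nearby before time 1. A given dimer arises in this way from boundedly many boundary edges, all of comparable weight. This proves (4).

By (2)–(4), we can now fix $\theta$ so small that
$$
E_F\Phi(F_1)\le\Phi(F)-c_1\Gamma(F).
$$
Suppose $0\notin F$. For each $y\in F$, an $\ell^1$ geodesic from $0$ to $y$ contains an end $x$ of a boundary edge, and $\psi(y)=\psi(x)\psi(y-x)$. Hence $\Phi(F)\le k\,\Gamma(F)\sum_x\psi(x)$. So there is $\gamma>0$ such that
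$$
E_F\Phi(F_1)\le e^{-\gamma}\Phi(F)\quad\text{whenever }0\notin F.\tag{5}
$$

Stable sets have no isolated sites, so $x\in F$ implies $\Phi(F)\ge\psi(x)$. In particular, (5) applies whenever $\Phi(F)<1$. Thus $e^{\gamma n}\Phi(F_n)$, stopped when it first reaches $e^{-3d\theta L}$, is a supermartingale. For large $L$ it starts below $e^{-7d\theta L/2}$, so with probability tending to 1 it is never stopped. In that case $F_n\cap B_{3L+c_0n}=\emptyset$ for all integers $n\ge0$, where $c_0=\gamma/(d\theta)$.

To enter $B_{2L+c_0t}$ between two integer times would require a chain of order $L$ successive rate-one additions in one unit of time. The probability that this happens before time $C_0L$ tends to 0. ∎

### 3.3 Conclusion

Let $T=4dL/c_0+1$. By finite speed of propagation, there is an integer $K$, independent of $L$, such that $F$ and $F^{B_{KL}}$ agree on $B_{(4d+2)L}$ up to time $T$ with probability tending to 1.

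Let $\mathcal E$ be the event that the process $\xi^{B_{4dL},B_{KL}}$ has no 2 in $B_{2L}$ during $[0,T]$, and is identically 1 on $B_{(4d+2)L}$ at time $T$. Choose first $L$ large, with $N\subset B_L$, and then $M$ large. Lemmas 4 and 5 give $P(\mathcal E)>1-\varepsilon_K$. By continuity, this remains true in a neighbourhood of $(kM,1,kM^2,M)$. Fix parameters in that neighbourhood.

Declare $(z,n)$ open if the translate of $\mathcal E$ by $(Lz,nT)$ occurs. Lemma 3 applies.

Suppose first that $\xi_0\equiv1$ on $B_{4dL}$. By monotonicity and induction, if $(z,n)$ is reached, then $\xi_{nT}\equiv1$ on $Lz+B_{4dL}$ and there is no 2 in $(Lz+B_{2L})\times[nT,(n+1)T]$. Lemma 3(a) gives $P(\xi_t(0)=1)\ge0.9e^{-\delta_1T}$ for all $t$.

Assign to $(x,t)$ the cell $(\lfloor x/L\rfloor,\lfloor t/T\rfloor)$. The ancestral line of a 2 at $(x,t)$ goes back to time 0 through adjacent unreached cells. If $|x|\le Lt/(3T)$ and $t$ is large, the first cell $(z,n)$ has $|z|\le n/2$. The path then travels a distance at least $n/5$ inside the cone. By Lemma 3(b), the event
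$$
\mathcal A=\Big\{\liminf_{t\to\infty}t^{-1}\inf\{|x|:\xi_t(x)=2\}\ge L/(3T)\Big\}
$$
has probability at least $0.9$.

Now start from any configuration containing a 1. The 1's fill $B_{4dL}$ at time 1 with positive probability, which proves part 1. They fill some translate of $B_{4dL}$ with probability bounded below. Since $\mathcal A$ is invariant under shifts of space and time, $P_\xi(\mathcal A)$ is bounded below over all $\xi$ containing a 1. By Lévy's zero–one law, $\mathcal A$ holds almost surely on survival of the 1's. This proves part 2 with $c=L/(4T)$. ∎

## 4. The invasion number

From now on $x\sim y$ denotes nearest neighbours and $k=2d$. Until the final proof in Section 5, the rates $\delta_1,\delta_2>0$ may be in either order. Put $w=\delta_1/\delta_2$. Let $n_i(x)$ and $v(x)$ be the indicators that $x$ has type $i$ and that $x$ is vacant.

When $L$ is large, long-range births look locally like immigration. We therefore study the *local process* $\zeta$, with parameters $b_1,b_2,\lambda\ge0$ and transitions
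$$
i\to0\ \text{ at rate }\delta_i,\qquad 0\to i\ \text{ at rate }\delta_i\Big(b_i+\lambda\sum_{y\sim x}n_i(y)\Big).
$$
It is built from death marks, immigration marks and arrows.

### 4.1 Regularity

Fix $\lambda_0>0$ with $k\lambda_0(\delta_1+\delta_2)<\delta_*$, and assume $\lambda\le\lambda_0$. Explore backwards from $(x,t)$ by following the time line down to the last common death mark. At each arrow pointing into the explored segment, repeat the procedure from the arrow's source.

This exploration is dominated by a subcritical branching process with exponential lifetimes. So its number of arrows and its total length have all moments. The marks in the explored set determine $\zeta_t(x)$. Hence there is a unique stationary law, and it is invariant under all lattice symmetries. In this section $E$ refers to the stationary process.

For a local function $f$, the expectation $Ef$ is $C^\infty$ in $(b_1,b_2,\lambda)$, up to the boundary of the parameter set. Its derivatives are
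$$
\partial_1\cdots\partial_j\,Ef=\int E[\nabla_{m_1}\cdots\nabla_{m_j}f]\,dm_1\cdots dm_j.\tag{6}
$$
Here $\nabla_m$ is the change caused by adding the mark $m$. The mark $m_l$ ranges over those governed by the $l$-th differentiated parameter, and $dm_l$ is their intensity per unit of that parameter.

To justify this, first restrict arrows and immigration marks to a finite window. Then (6) is the standard perturbation formula for a finite Poisson process [LP, Ch. 19]. The integrand vanishes unless all added marks lie in the exploration performed after adding them. The probability of that event does not depend on $b_1,b_2$ and is largest at $\lambda=\lambda_0$. It is integrable, by the Mecke formula and the moment bounds above. Dominated convergence removes the window.

We use two consequences of (6).

First, Taylor coefficients at $\lambda=0$ can be computed on finite graphs. Give each edge its own rate $\lambda_{xy}$. The coefficient of $\lambda^j$ is the sum of the coefficients of all monomials of degree $j$ in these rates. Each of those can be computed with only the edges of that monomial present.

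Second, at $(b_1,b_2)=(0,b)$ define
$$
u(b)=En_2(0),\qquad U(b)=\partial_{b_1}En_1(0).
$$
Let $\zeta'$ be the stationary process with these parameters and one extra type-1 immigration mark at the space-time origin. By (6) and translation invariance,
$$
U(b)=\delta_1E\int_0^\infty\#\{x:\zeta'_t(x)=1\}\,dt.\tag{7}
$$

**Proposition 6.** *Put $r=1+b$. Uniformly for $b$ in compact subsets of $(0,\infty)$,*
$$
bU(b)-u(b)=k(k-1)\lambda^4\,\frac{b^2(1-w^2)\big(r-(r-2)w\big)}{3r^5(r+w)(r+2w)(2r+w)}+O(\lambda^5).
$$

We prove this in the next three subsections. Take $b_1,b_2>0$ for now. Put $\sigma(x)=b_2n_1(x)-b_1n_2(x)$. For a local function $G$ of the vacancy field $v$, define
$$
D(G)=E[\sigma(0)G].
$$
Then $bU(b)-u(b)$ is the derivative of $D(1)$ with respect to $b_1$ at $(0,b)$.

### 4.2 An exact identity

Fix a unit vector $e$. We claim that
$$
D(1)=k\lambda D(v(e)),\qquad D(v(e))=\lambda\chi\sum_{z\sim e,\ z\ne0}D\big(v(e)v(z)\big),\tag{8}
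$$
where
$$
\chi=\frac{\delta_1+\delta_2}{\delta_1(1+b_1)+\delta_2(1+b_2)}.
$$

The generator $\mathcal L$ satisfies $\mathcal Ln_i(x)=\delta_ig_i(x)$, with
$$
g_i(x)=v(x)\Big(b_i+\lambda\sum_{y\sim x}n_i(y)\Big)-n_i(x).
$$
The equation $E[b_2g_1(x)-b_1g_2(x)]=0$ is the first identity in (8).

Let $C_{ij}=E[g_i(e)n_j(0)]$. Stationarity of $n_i(e)n_j(0)$ and reflection symmetry give $\delta_iC_{ij}+\delta_jC_{ji}=0$. Thus, for some number $s$,
$$
C_{11}=C_{22}=0,\qquad C_{12}=\delta_2s,\qquad C_{21}=-\delta_1s.
$$
There is a lattice symmetry exchanging $0$ and $e$. For each $y\sim e$, there is also one that fixes $e$ and exchanges $0$ and $y$. So only the immigration terms survive in $C_{12}-C_{21}$, which gives $(\delta_1+\delta_2)s=-D(v(e))$. Consequently
$$
D\big(g_1(e)+g_2(e)\big)=b_2C_{21}-b_1C_{12}=\frac{b_2\delta_1+b_1\delta_2}{\delta_1+\delta_2}\,D(v(e)).
$$
On the other hand,
$$
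g_1(e)+g_2(e)=(1+b_1+b_2)v(e)+\big(k\lambda v(e)-1\big)-\lambda v(e)\sum_{z\sim e}v(z).
$$
Apply $D$. The middle term vanishes by the first identity, and the term $z=0$ vanishes because $\sigma(0)v(0)=0$. Comparing the two expressions proves (8).

### 4.3 Reduction to three sites

By (8), it suffices to know $D$ to second order in $\lambda$. So consider a finite graph with at most two edges, and on it the probability measure
$$
\nu(\zeta)\propto\prod_xb_{\zeta(x)}\prod_{\{x,y\}}\Big(1+\lambda_{xy}\sum_{i=1}^2\frac{n_i(x)n_i(y)}{b_i}\Big),\qquad b_0:=1.
$$
Expand the product over edges, as in the random-cluster representation of the Potts model. A cluster of type $i$ with $j$ sites is a tree, so it carries the factor $b_i^{\,j}b_i^{-(j-1)}=b_i$. Given the occupied set and the clusters, each cluster therefore has type $i$ with probability proportional to $b_i$. Hence $\nu(\sigma(0)G)=0$ for every function $G$ of the vacancies.

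If no two edges meet, $\nu$ satisfies detailed balance, so $D(G)=0$ on that graph.

Suppose instead that the edges form a path $x,y,x'$. Then $\nu$ satisfies detailed balance for $\mathcal L+\lambda_{xy}\lambda_{yx'}\mathcal R$, where
$$
\mathcal R\varphi=\sum_i\frac{\delta_i}{b_i}\,n_i(x)v(y)n_i(x')\big[\varphi(\zeta^{y\to i})-\varphi(\zeta)\big]
$$
and $\zeta^{y\to i}$ is $\zeta$ with state $i$ at $y$. Let $f=\sigma(0)G$ and $\varphi=\int_0^\infty(e^{t\mathcal L}f-Ef)\,dt$, so that $\mathcal L\varphi=Ef-f$. Integrating against $\nu$ gives
$$
Ef=-\lambda_{xy}\lambda_{yx'}\,\nu(\mathcal R\varphi).\tag{9}
$$

It follows that $D(G)=O(\lambda^2)$ on $\mathbb Z^d$. The coefficient of $\lambda^2$ is the sum, over two-edge paths, of $-\nu(\mathcal R\varphi)$ evaluated at zero edge rates. In particular, (8) gives $D(v(e))=O(\lambda^3)$.

At zero edge rates the sites are independent reversible chains. Let $P_t$ be their transition matrix. Their stationary law is $(q,qb_1,qb_2)$, where $q=1/(1+b_1+b_2)$. Both $\sigma$ and $\bar v=v-q$ have mean zero under this law.

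Suppose $f$ is a product of such mean-zero functions over a set of sites. A path can contribute only if it contains the whole set, by independence. Its middle site must also belong to the set, since otherwise $\mathcal R\varphi=0$.

Fix $z\sim e$ with $z\neq0$, so that $0$ and $z$ are not adjacent. No path contributes to $D(\bar v(z))$, which is therefore $O(\lambda^3)$. Only the path $0,e,z$ contributes to $D(\bar v(e)\bar v(z))$. Since $v(e)v(z)=\bar v(e)\bar v(z)+q\bar v(z)+qv(e)$, we obtain
$$
D\big(v(e)v(z)\big)=\kappa\lambda^2+O(\lambda^3),
$$
where, by (9),
$$
\kappa=-\sum_i\frac{\delta_i}{b_i}\,q(qb_i)^2\int_0^\infty P_t\sigma(i)\,\big[P_t\bar v(i)-P_t\bar v(0)\big]\,P_t\bar v(i)\,dt .
$$
In this formula the arguments $0$ and $i$ are states of the one-site chain. For $i=1,2$ put
$$
a_i(t)=P_t(i,0)-q,\qquad\omega_i(t)=P_t(1,i)-P_t(2,i).
$$
The backward equation gives $a_i'=\delta_i[P_t\bar v(0)-P_t\bar v(i)]$. Reversibility gives $b_iP_t\sigma(i)=b_1b_2\,\omega_i$. Substituting into (8),
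$$
D(1)=k(k-1)\lambda^4\chi\,b_1b_2q^3J+O(\lambda^5),\qquad J=\sum_{i=1}^2\int_0^\infty\omega_ia_ia_i'\,dt.\tag{10}
$$

### 4.4 Evaluation

Formula (10) identifies the Taylor coefficients of $D(1)$ in $\lambda$ through order four. Since $D(1)$ is jointly smooth, we may differentiate the expansion with respect to $b_1$ at $(0,b)$, and the remainder is still $O(\lambda^5)$, locally uniformly in $b$. The integral $J$ is continuous at $b_1=0$, because its integrand decays exponentially, uniformly in $b_1$. It remains to compute $J$ there.

Rescale time so that $\delta_2=1$ and $\delta_1=w$. Then $q=1/r$ and $\chi=(1+w)/(r+w)$. Put $h(t)=\int_0^te^{-ws}e^{-r(t-s)}\,ds$. Solving the three-state chain gives
$$
a_2=-\frac{e^{-rt}}r,\qquad a_1=a_2+(w-1)h,\qquad\omega_1=e^{-wt},\qquad\omega_2=-e^{-wt}-(w-1)h .
$$
Integrating by parts,
$$
J=\frac w2\int_0^\infty e^{-wt}(a_1^2-a_2^2)\,dt+\frac{w-1}r\int_0^\infty e^{-2rt}h\,dt .
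$$
We have
$$
\int_0^\infty e^{-st}h\,dt=\frac1{(s+w)(s+r)},\qquad\int_0^\infty e^{-st}h^2\,dt=\frac2{(s+2w)(s+w+r)(s+2r)} .
$$
Therefore
$$
J=\frac{w-1}{(r+2w)(2r+w)}\Big[-\frac wr+\frac{w-1}3+\frac{r+2w}{3r^2}\Big]=\frac{(1-w)\,b\,\big(r-(r-2)w\big)}{3r^2(r+2w)(2r+w)} .
$$
Multiplying by $k(k-1)\lambda^4\chi\,b\,q^3$ proves Proposition 6. ∎

### 4.5 Mutual invasibility

Return to the kernel $p_{\eta,L}$, with $\rho_1=\rho_2=\rho>1$. Put $\lambda=\rho\eta/k$ and $\rho'=\rho(1-\eta)$. Take $\eta$ so small that $\lambda\le\lambda_0$ and $\rho'>1$.

The function $u$ is continuous and nondecreasing. Comparison with two-state chains gives
$$
\frac b{1+b}\le u(b)\le\frac{b+k\lambda}{1+b+k\lambda}.
$$
So the iterates of $b\mapsto\rho'u(b)$, started at $\rho'$, decrease to a fixed point $b_*\in[\rho'-1,\rho')$, and $b_*=\rho-1+O(\eta)$.

The *invasion number* of type 1 is $\rho'U(b_*)=b_*U(b_*)/u(b_*)$. By Proposition 6,
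$$
\rho'U(b_*)=1+\frac{k-1}{k^3}\cdot\frac{(\rho-1)(1-w^2)\big(\rho-(\rho-2)w\big)}{3(\rho+w)(\rho+2w)(2\rho+w)}\,\eta^4+O(\eta^5).
$$
For small $\eta$ this exceeds 1 in each of the following cases:
$$
w<1;\qquad\text{or}\qquad w>1\ \text{ and }\ \rho>\frac{2w}{w-1}.\tag{11}
$$
Thus the longer-lived type can always invade, and the shorter-lived type can also invade when $\rho$ is large enough.

## 5. Proof of Theorem 2

**Lemma 7.** *In the setting of Section 4.5, suppose $\rho'U(b_*)>1$. There are $K$ and $T$ such that the following holds for every $\varepsilon>0$, all large $m$, and all $L\ge L_1(\varepsilon,m)$. If $A\subset B_L$ and $\#A=m$, then with probability greater than $1-\varepsilon$, the configuration $\xi_T^{A,B_{KL}}$ has at least $m$ 1's in each box $Lz+B_L$ with $|z|\le2$.*

*Proof.* Write $\xi=\xi^{A,B_{KL}}$. We realize the long-range births as follows.

- Each site emits *seeds* at rate $\rho'\delta_1$, with independent displacements uniform on $B_L\setminus\{0\}$. A seed produces a 1 if its source is a 1 and its target is vacant.
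- Each site $x$ carries Poisson marks $(t,s)$ of intensity $\delta_2\,dt\,ds$, with $s\in[0,\rho']$. Such a mark produces a 2 if $x$ is vacant and $s\le\rho'f_{t-}(x)$. Here $f_t(x)$ is the fraction of 2's in $x+(B_L\setminus\{0\})$.

A *boxed process at level $c$* is the local process with $(b_1,b_2)=(0,c)$ in a box $x+B_\ell$, started from all 2's, with frozen 2's outside. It uses the death marks and nearest-neighbour arrows of $\xi$, and it uses the marks with $s\le c$ for immigration. By monotonicity, $\xi$ dominates it as long as $\rho'f_t\le c$ on the box.

By continuity, fix $b\in(b_*,\rho')$ with $\rho'U(b)>1$.

*Step 1: an upper bound on the density of 2's.* We claim that there are $K_0,T_0$ such that, for any fixed $K$ and $T$, with probability tending to 1 as $L\to\infty$, uniformly in $A$,
$$
\rho'f_t(x)\le b\quad\text{for all }x\in B_{(K-K_0)L},\ t\in[T_0,T].\tag{12}
$$
By the definition of $b_*$ and continuity of $u$, there is a finite sequence $\rho'=c_0,c_1,\dots,c_I=b$ in $(0,\rho']$ with $c_{j+1}>\rho'u(c_j)$. The bound $\rho'f_t\le c_0$ is trivial. Suppose the bound $c_j$ holds in a space-time region.

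The backward exploration is finite. So we can choose $\ell,S$ large and then $\tau>0$ small, such that the following event has probability less than $c_{j+1}/\rho'$: a boxed process at level $c_j$ has a 2 at its centre at some time between $S$ and $S+\tau$ after its start.

Start such a process around every site at every time in $\tau\mathbb Z$. For each starting time, the indicators of these events have a fixed finite range of dependence. By Hoeffding's inequality, their average over a translate of $B_L\setminus\{0\}$ exceeds $c_{j+1}/\rho'$ with probability exponentially small in $L^d$. A union bound now gives the bound $c_{j+1}$ on the region shrunk by $2L$ in space and $S+\tau$ in time. Induction proves (12).

*Step 2: a branching process of colonies.* To a seed landing at $(x,t)$ attach a *colony*. This is the boxed process at level $b$ in $x+B_\ell$, run from time $t-S$ to time $t+S$, with one type-1 immigration mark at $(x,t)$. The *children* of the seed are the seeds emitted by the 1's of its colony.

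As $\ell,S\to\infty$, the state of the centred colony at any given space-time point eventually equals that of $\zeta'$. By (7) and Fatou's lemma, we can fix $\ell$ and $S\ge1$ so that the mean number $R$ of children exceeds 1. The number of children is dominated by a Poisson variable whose mean does not depend on $L$.

A site $x\in A$ starts a family if it has no death mark before time $T_0+S+1$ and emits a seed during $[T_0+S,T_0+S+1]$. The first such seed is generation 0.

Consider first the idealized model in which every colony uses fresh independent marks. In the rest of this step, $c$ denotes positive constants independent of $n$ and $L$.

The family of $x$ has on average $cR^n$ seeds in generation $n$. They land in a fixed time interval of length $nS+1$. So for some $T=T(n)$, independent of $L$, the mean number landing during $[T-1,T]$ is at least $cR^n/n$. With probability at least $c$, such a seed finds its target vacant in its colony and the resulting 1 lives until time $T$.

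Condition on the genealogy, the times, and the positions of the sources within their boxes. The $n+1$ long displacements along a line of descent are still independent and uniform. For large $n$, a sum of $n+1$ independent uniform variables on $[-1,1]^d$ has density at least $cn^{-d/2}$ on $[-4,4]^d$, by the local limit theorem.

Let $X_{x,z}$ count those generation-$n$ seeds in the family of $x$ that land in $(Lz+B_L)\times[T-1,T]$ and produce a 1 that lives until time $T$. For large $L$, uniformly in $x\in B_L$ and $|z|\le2$,
$$
EX_{x,z}\ge cR^nn^{-1-d/2}.
$$
Fix $n$ so that this is at least 2. This fixes $T$, and we put $K=K_0+n+4$. The variables $X_{x,z}$ are independent over $x\in A$, with second moments bounded uniformly in $L$. Chebyshev's inequality gives
$$
P\Big(\sum_{x\in A}X_{x,z}<m\Big)\le C/m.\tag{13}
$$

*Step 3: comparison.* Fix $m$, and reveal the actual colonies one at a time, up to generation $n$. As long as their boxes are disjoint from each other and from $A$, they use disjoint sets of marks and so follow the idealized law. Each new centre is uniform on a set of order $L^d$ sites, and the total number of colonies has bounded second moment. So the probability of any overlap is $O(L^{-d})$.

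For large $L$, all these boxes lie in $B_{(K-K_0)L}$, and no colony starts before time $T_0$. On the event (12), induction over generations shows that $\xi$ dominates every colony up to time $T$. The lemma now follows from (12) and (13). ∎

*Proof of Theorem 2.* For type 1 we have $w=\delta_1/\delta_2<1$. By (11), Lemma 7 applies for small $\eta$. Take $\varepsilon=\varepsilon_K$. Take $m$ so large that, of $m$ given 1's, at least one lives for time $T$ with probability greater than $0.9$. Then take $L$ large. There are finitely many sets $A$, so these strict inequalities remain true in a neighbourhood of $(\rho\delta_1,\delta_1,\rho\delta_2,\delta_2)$.

Start from independent uniform states in $\{1,2\}$. Call $(z,n)$ *good* if $\xi_{nT}$ has at least $m$ 1's in $Lz+B_L$. In that case choose $m$ of them by a fixed rule, and declare the cell closed if the corresponding translate of the event in Lemma 7 fails. All other cells are open. Lemma 3 applies.

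For large $L$ the origin cell is good with probability at least $0.9$, and then every reached cell is good. So $(0,n)$ is good with probability at least $0.8$, and
$$
P(B_L\text{ contains a 1 at time }t)\ge0.7\quad\text{for all }t\ge0.\tag{14}
$$
By translation invariance, type 1 persists. This proves part 1.

Now suppose $\rho>2\delta_2/(\delta_2-\delta_1)$. Then the second case of (11) holds with $w=\delta_2/\delta_1$. Exchanging the types gives (14) for the 2's as well, for small $\eta$, large $L$ and a possibly smaller neighbourhood. Thus both types persist, and at every time $B_L$ contains both with probability at least $0.4$.

Let $\mu$ be a subsequential limit of the time-averaged laws. It is translation invariant, and it is stationary because the process is Feller. The set $\mathcal C$ of configurations containing both types satisfies $\mu(\mathcal C)\ge0.4$. The process cannot enter $\mathcal C$ from outside, so in stationarity it almost surely does not leave $\mathcal C$ either. Hence $\mu(\cdot\mid\mathcal C)$ is stationary and translation invariant. By translation invariance, each type almost surely occupies infinitely many sites under this law. ∎
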